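# STRONGLY EQUIVALENT NONISOMORPHIC BANACH SPACES AND THE FAILURE OF THE MAIN GAP FOR METRIC THEORIES

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that Shelah's Main Gap theorem does not extend to continuous logic. The theory of the Banach space $L_3(L_4(L_5))$ has finitely many models of each density $\aleph_n$ and $2^\lambda$ models of each density $\lambda\ge\aleph_\omega$. In regular densities above $\aleph_\omega$ it has nonisomorphic models which are equivalent in long Ehrenfeucht–Fraïssé games.

## 1. Introduction

Hyttinen and Tuuri [HT] and Hyttinen and Shelah [HS] constructed nonisomorphic models which cannot be told apart by long Ehrenfeucht–Fraïssé games (see Definition 2.1). Such constructions start from a property like instability or unsuperstability. For countable first-order theories the properties which cause nonstructure are known exactly. Below, $I(\lambda,T)$ is the number of nonisomorphic models of $T$ of size $\lambda$.

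**1.1 Theorem.** ([Sh1], Chapters XII and XIII) *Let $T$ be a countable complete first-order theory.*

*(i) If $T$ is superstable and shallow and has neither DOP nor OTOP, then $I(\aleph_\alpha,T)<\beth_{\omega_1}(|\alpha|+\aleph_0)$ for all $\alpha>0$. Otherwise $I(\lambda,T)=2^\lambda$ for all uncountable $\lambda$.*

*(ii) If $T$ is superstable and has neither DOP nor OTOP, and $\mathcal A,\mathcal B$ are models of $T$ of size $\lambda>2^{\aleph_0}$, then $\mathcal A\equiv^\lambda_\omega\mathcal B$ implies $\mathcal A\cong\mathcal B$.*

Much of stability theory carries over to complete metric structures, where size means density character. In particular Morley's categoricity theorem holds for them, by Ben Yaacov [BY] and Shelah and Usvyatsov [SU]. We show that Theorem 1.1 does not carry over.

We construct, in ZFC, a complete theory $T$ in a countable continuous language with these properties:

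(a) $T$ is separably categorical, $\omega$-stable and shallow, and has neither DOP nor OTOP;

(b) $I(\aleph_n,T)$ is finite for all $n<\omega$;

(c) $I(\lambda,T)=2^\lambda$ for all $\lambda\ge\aleph_\omega$;

(d) in every regular density $\lambda>\aleph_\omega$, $T$ has models with
$$\mathcal A\equiv^\lambda_\omega\mathcal B\quad\text{and}\quad\mathcal A\not\cong\mathcal B,$$
and if $\lambda^{<\lambda}=\lambda$, then $\omega$ can be replaced by any tree of size $\le\lambda$ without a chain of length $\lambda$.

Moreover, (b)–(d) hold for the theory of $L_p(L_q(L_r))$, $2<p<q<r<\infty$, in the pure language of Banach spaces. The models of that theory are the Banach spaces which have an ultrapower isometric to an ultrapower of $L_p(L_q(L_r))$.

By (a) and (d), Theorem 1.1 (ii) fails. By (b), $T$ does not satisfy the second alternative of Theorem 1.1 (i). By (c), it violates the bound in the first alternative wherever that bound improves on the trivial bound $2^{\aleph_\alpha}$, for example at $\alpha=\omega_1$ under GCH. Whatever the cardinal arithmetic, no countable first-order theory has this spectrum, since for those theories $I(\aleph_1,T)<\aleph_0$ implies $I(\aleph_\omega,T)\le\aleph_0$ (see [HHL]).

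We leave open the weaker dichotomy in which $2^\lambda$ models are required only for all sufficiently large $\lambda$. By (a) and (c), it would need a new dividing line.

The idea is the following. A model is a measurable family of spaces over a measure space. Below $\aleph_\omega$ the relevant invariants take finitely many values, so they are constant on the parts of a finite partition. With infinitely many cardinals available, an invariant can be a real number. A measure algebra supplies $\lambda$ random reals, and a set of such reals can code a structure of size $\lambda$.

Chapters 2 and 3 rest on Maharam's classification of measure algebras over a subalgebra [Ma]. The use of lattice-valued norms comes from Haydon, Levy and Raynaud [HLR] and from Henson and Raynaud [HR], who studied the theory of $L_p(L_q)$. The $\omega$-stability of $L_p$ lattices is proved in [BBH]. Lemma 5.4 is a variant of known constructions (compare [HT] and [Sh2]). The passage from lattices to Banach spaces in Chapter 6 follows Raynaud [Ra].

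## 2. Basic definitions

Here we define the theory $T$ and reduce the study of its models to that of measure algebras. We use [BBHU] for continuous logic and [LT], [MN] for Banach lattices. All spaces are real. Numbers $2<p_1<p_2<p_3<\infty$ are fixed throughout.

**2.1 Definition.** ([HS]) Let $t$ be a nonempty tree and $\lambda$ a cardinal. In each round of the game $G^\lambda_t(\mathcal A,\mathcal B)$, player $\forall$ picks an element of $t$ above those he picked earlier, and a sequence of fewer than $\lambda$ elements from one of the models. Player $\exists$ answers with a sequence of the same length from the other model. The correspondence built so far must preserve the values of atomic formulas. The first player who cannot move loses. The notation $\mathcal A\equiv^\lambda_t\mathcal B$ means that $\exists$ has a winning strategy.

**2.2 Definition.** A *tower* $X$ consists of Banach lattices $X_0=\mathbb R,X_1,X_2,X_3$ and maps $N_i:X_i\to X_{i-1}^+$, $i=1,2,3$, such that the following hold for $N=N_i$ and $p=p_i$:

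(i) $\|Nf\|=\|f\|$, $N(cf)=|c|Nf$, $N(f+g)\le Nf+Ng$, and $|f|\le|g|$ implies $Nf\le Ng$;

(ii) $N\big((|f|^p+|g|^p)^{1/p}\big)=\big((Nf)^p+(Ng)^p\big)^{1/p}$;

(iii) the range of $N$ is dense in $X_{i-1}^+$;

(iv) if $f\ge0$, $0\le g\le Nf$ and $\varepsilon>0$, then there is $h\in X_i$ with $\||h|-f\|<\varepsilon$ and $\|N(h^+)-g\|<\varepsilon$.

We omit the index of $N$ and $p$ when the level $i$ is clear. The expressions in (ii) are given by Krivine's functional calculus ([LT], 1.d). On bounded sets they are uniform limits of lattice terms, uniformly in all Banach lattices. So towers are the models of a theory $T$ in the countable language of three Banach lattices with the maps $N_2,N_3$. The axioms have the form $\sup\inf\varphi=0$ with $\varphi$ quantifier-free. A *subtower* is a closed substructure which is a tower.

**2.3 Definition.** A *labelled tree* is a rooted tree $S$ with levels $0,1,2,3$, in which every node of level $<3$ has a successor and every node $s$ other than the root carries an infinite set $K_s$. Write $s^-$ for the predecessor of $s$. Let $\Omega_{\rm root}$ be a point and $\Omega_s=\Omega_{s^-}\times2^{K_s}$, with the product measure.

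Let $X_0(S)=\mathbb R$. The elements of $X_i(S)$ are the families $f=(f_s)$, indexed by the nodes of level $i$, such that $f_s$ is a measurable function on $\Omega_s$ modulo null sets, only countably many $f_s$ are nonzero, and
$$(Nf)_r(\omega)=\Big(\sum_{s^-=r}\int|f_s(\omega,y)|^{p_i}\,dy\Big)^{1/p_i}$$
defines an element of $X_{i-1}(S)$. The norm is $\|f\|=\|Nf\|$.

Then $X(S)$ is a tower. Only (iv) needs a comment. Choose a uniformly distributed map $U_s:2^{K_s}\to[0,1]$ for each $s$. Put $h_s=f_s$ where $U_s(y)\le\theta_{s^-}(\omega)$, and $h_s=-f_s$ elsewhere. By the intermediate value theorem the measurable thresholds $\theta_r$ can be chosen so that $N(h^+)=g$.

If $S$ is a single branch and all $K_s$ are countable, then $X_3(S)=L_{p_1}(L_{p_2}(L_{p_3}))$.

**2.4 Lemma.** *Let $X$ be a tower.*

*(i) Each $X_i$ has order continuous norm. Hence its band projections form a complete Boolean algebra $B_i$.*

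*(ii) There is a complete embedding $e\mapsto\hat e$ of $B_{i-1}$ into $B_i$ such that $N(\hat ef)=eNf$.*

**Proof.** (i) We use induction on $i$. By [MN], 2.4.2, it suffices to show that a disjoint sequence with $0\le f_n\le f$ tends to $0$. The elements $g_n=N(f_0+\dots+f_n)$ increase and are bounded by $Nf$, so they converge. By 2.2 (ii), $Nf_{n+1}=(g_{n+1}^p-g_n^p)^{1/p}\to0$.

(ii) Let $e\in B_{i-1}$ and $f\in X_i^+$. By 2.2 (iv) choose $h_n$ with $|h_n|\to f$ and $N(h_n^+)\to eNf$. By 2.2 (ii), $N(h_n^-)\to(1-e)Nf$. Therefore
$$N(h_n^+\wedge h_m^-)\le N(h_n^+)\wedge N(h_m^-)\to0\qquad(n,m\to\infty).$$
Also $h_n^+\le h_m^++(h_n^+\wedge h_m^-)+\big||h_n|-|h_m|\big|$. So $(h_n^+)$ is a Cauchy sequence. Its limit $f'$ satisfies $Nf'=eNf$ and $N(f-f')=(1-e)Nf$.

It follows that the ideals $\{f: eNf=Nf\}$ and $\{f:eNf=0\}$ are complementary bands. Let $\hat e$ be the projection onto the first. Then $N(\hat ef)=eNf$, and $e\mapsto\hat e$ preserves meets and complements. It is one-one by 2.2 (iii). It is complete because $e_\alpha\downarrow0$ implies $\|\hat e_\alpha f\|=\|e_\alpha Nf\|\to0$. $\square$

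From now on we identify $e$ with $\hat e$, so that
$$\{0,1\}=B_0\subseteq B_1\subseteq B_2\subseteq B_3 .$$
We write $ab$ for the meet and $a-b$ for $a(1-b)$. For $f\in X_i$, let $[f]\in B_i$ be the projection onto the band generated by $f$. Elements of this form are called *small* in $B_i$. They form an order dense $\sigma$-ideal, and each of them satisfies the countable chain condition. The *cover* $\bar b$ of $b\in B_i$ is the least element of $B_{i-1}$ above $b$. By Lemma 2.4, $\overline{[f]}=[Nf]$.

In $X(S)$, the algebra $B_i$ is the product of the measure algebras of the spaces $\Omega_s$, $s$ of level $i$. We write $1_s$ for the unit of the factor $s$.

**2.5 Lemma.** *Let $b\in B_i$.*

*(i) If $u\in X_{i-1}^+$ and $[u]\le\bar b$, then $Nv=u$ for some $v\in bX_i^+$. If $b$ is small and $[u]=\bar b$, we can have $[v]=b$.*

*(ii) If $\bar b=1$, then replacing $X_j$ by $bX_j$ for all $j\ge i$ gives a subtower, denoted $bX$.*

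**Proof.** (i) Since $[u]$ satisfies the countable chain condition, we may assume that $b=[f]$, $f\ge0$ and $[Nf]=[u]$. Consider the increasing sequence of operators
$$s_n=2^{-n}\sum_{k=1}^{n2^n}\big[(u-k2^{-n}Nf)^+\big].$$
By Freudenthal's spectral theorem, $s_nNf\to u$. By Lemma 2.4, $N(s_nf)=s_nNf$ and $\|s_nf-s_mf\|=\|s_nNf-s_mNf\|$. So $v=\lim s_nf$ is as required.

(ii) Axiom 2.2 (iii) follows from (i). For 2.2 (iv), replace $h$ by $bh$. $\square$

**2.6 Definition.** (i) Let $C$ be a complete subalgebra of a complete Boolean algebra $A$, and let $0\ne a\in A$. The *type* $\tau(a)$ of $a$ over $C$ is the least size of a set which, together with $\{ca:c\in C\}$, completely generates $\{a'\in A:a'\le a\}$. If $\tau(a)=0$, then $a$ is a *relative atom*. If $\tau(a')=\kappa$ for all nonzero $a'\le a$, then $a$ is *homogeneous of type* $\kappa$. In $B_i$, types are taken over $B_{i-1}$.

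(ii) A *thread* is a sequence $u_0=1,u_1,\dots,u_k$ with $u_i\in X_i^+$ and $Nu_i=u_{i-1}$. Given a thread, we put $A_i=A(u_i)=\{b\in B_i:b\le[u_i]\}$. We regard $A_{i-1}$ as a subalgebra of $A_i$ by $e\mapsto e[u_i]$.

The function $\tau$ is monotone, and an element of finite type has a relative atom below it. Every positive unit vector ends a unique thread. The ideal generated by $u_i$ consists of the elements $\phi u_i$ with $\phi\in L^\infty(A_i)$.

**2.7 Lemma.** *(i) For any thread, the algebras $A_i$ carry compatible strictly positive probability measures $\mu$ such that, with $E$ denoting conditional expectation,*
$$N(\phi u_i)=E(|\phi|^{p_i}\mid A_{i-1})^{1/p_i}\,u_{i-1}\qquad(\phi\in L^\infty(A_i)).$$

*(ii) If $b\ne0$ is small in $B_i$, then $\tau(b)$ is infinite and at most the density of $X_i$.*

**Proof.** (i) For $b\in A_i$ write $N(bu_i)=\pi(b)^{1/p}u_{i-1}$, where $\pi(b)\in L^\infty(A_{i-1})$. The map $\pi$ is additive by 2.2 (ii), countably additive by order continuity, and vanishes only at $0$. Also $\pi(1)=1$ and $\pi(eb)=1_e\pi(b)$ for $e\in A_{i-1}$. So $\mu(b)=\int\pi(b)\,d\mu$ extends $\mu$ from $A_{i-1}$ to $A_i$, and $\pi(b)=E(1_b\mid A_{i-1})$. The formula follows for simple $\phi$ by 2.2 (ii), and in general by continuity.

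(ii) Let $b=[u_i]$. The upper bound holds because $a\mapsto au_i$ embeds the measure algebra $A_i$ homeomorphically into $X_i$.

Suppose $a=[f]$ is a relative atom, where $f\ge0$. Take $h$ as in 2.2 (iv) for $g=\frac12Nf$. Then $[ah^+]=ea$ for some $e\in B_{i-1}$, so $ah^+=ea|h|$. Hence $\|h^+-ef\|<2\varepsilon$, and so $\|eNf-\frac12Nf\|<3\varepsilon$. But this norm equals $\frac12\|f\|$, a contradiction for small $\varepsilon$. $\square$

Let $C$ be a complete subalgebra of a probability algebra $A$. By *coordinates* for $A$ over $C$ we mean a family of independent events of measure $\frac12$ which is independent of $C$ and, together with $C$, completely generates $A$.

**2.8 Theorem.** ([Ma]; see [Fr], 331B and §333) *Let $C\subseteq A$ be as above.*

*(i) If $A$ has no relative atoms over $C$, then every $\phi\in L^\infty(C)$ with $0\le\phi\le1$ equals $E(1_a\mid C)$ for some $a\in A$.*

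*(ii) Let $\kappa$ be infinite. The unit of $A$ is homogeneous of type $\kappa$ over $C$ iff $A$ has coordinates over $C$ indexed by $\kappa$.* $\square$

**2.9 Definition.** Let $S$ be a labelled tree. An *$S$-frame* in $X$ is a family $(u_s)_{s\in S}$ such that:

(i) every branch of $S$ gives a thread;

(ii) on each level, the elements $[u_s]$ form a partition of unity;

(iii) for $s$ other than the root, $[u_s]$ is homogeneous of type $|K_s|$.

**2.10 Lemma.** *Let $(u_s)$ be an $S$-frame in $X$. Choose coordinates for each $A(u_s)$ over $A(u_{s^-})$, indexed by $K_s$. Then there is an isomorphism $X\cong X(S)$ which takes $u_s$ to the constant function $1$ on $\Omega_s$ and the chosen coordinates to those of $2^{K_s}$.*

**Proof.** The coordinates identify $A(u_s)$ with the measure algebra of $\Omega_s$. This gives a vector lattice isomorphism on the finite sums $\sum_s\phi_su_s$ with bounded $\phi_s$. On each level these sums are dense in both towers. By Lemma 2.7 and 2.2 (ii),
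$$N\Big(\sum_s\phi_su_s\Big)=\sum_r\Big(\sum_{s^-=r}E\big(|\phi_s|^p\mid A(u_r)\big)\Big)^{1/p}u_r .$$
So the map commutes with all $N_i$. It is therefore isometric and extends to the completions. $\square$

## 3. On structure below $\aleph_\omega$

We now classify the towers of density at most $\aleph_n$, for a fixed $n<\omega$. Let $X$ be such a tower and $W=\{\aleph_0,\dots,\aleph_n\}$. For $0\ne b\in B_i$, let $w(b)$ be the least infinite $\nu$ such that $b$ is a join of at most $\nu$ small elements of $B_i$. Then $w(b)\in W$. Put $w(0)=0$.

**3.1 Definition.** By downward induction we define finite sets $\mathcal P_i$ of *profiles* and $\mathcal C_i$ of *colours*. Let $\mathcal P_3=\{\emptyset\}$ and $\mathcal C_i=W\times\mathcal P_i$. Let $\mathcal P_{i-1}$ be the set of functions $m:\mathcal C_i\to W\cup\{0\}$ which are not identically $0$.

Let $e\ne0$ be small in $B_i$. Again by downward induction, we define the following.

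(i) If $i=3$, then $e$ has profile $\emptyset$. If $i<3$, then $e$ has profile $m$ when $w(e'b_c)=m(c)$ in $B_{i+1}$ for all $c\in\mathcal C_{i+1}$ and all nonzero $e'\le e$ in $B_i$.

(ii) If $i>0$, then $e$ has colour $(\kappa,m)$ when it is homogeneous of type $\kappa$ and has profile $m$.

(iii) For $c\in\mathcal C_i$, $b_c$ is the join of all elements of $B_i$ of colour $c$.

**3.2 Lemma.** *For $i>0$, the elements $b_c$, $c\in\mathcal C_i$, are disjoint and have join $1$. Every nonzero small element below $b_c$ has colour $c$. The unit of $B_0$ has a profile.*

**Proof.** We use downward induction on $i$. The functions $e\mapsto\tau(e)$ and $e\mapsto w(eb_c)$, $c\in\mathcal C_{i+1}$, are monotone and cardinal-valued, and there are finitely many of them. By minimizing them one after another, we find below any nonzero small element a nonzero $e$ below which they are all constant. By the induction hypothesis the values $w(eb_c)$ are not all $0$. So $e$ has a profile, and if $i>0$ it has a colour by Lemma 2.7 (ii).

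Having colour $c$ passes to smaller nonzero elements. It also passes to countable joins, because all the values involved are $0$ or infinite. The claims now follow from the countable chain condition. $\square$

We call the profile of $1\in B_0$ the *profile of $X$*. Put $\aleph_0^*=1$, and $\nu^*=\nu$ for all other cardinals $\nu$.

**3.3 Lemma.** *Suppose $e\in B_{i-1}$ has profile $m$, and $c\in\mathcal C_i$. Then $eb_c$ is the join of $m(c)^*$ disjoint small elements of $B_i$, each with cover $e$.*

**Proof.** Let $\nu=m(c)$. The case $\nu=0$ is trivial. If $\nu=\aleph_0$, then $eb_c$ is itself small and has cover $e$.

Otherwise write $eb_c=\bigvee_{\xi<\nu}y_\xi$ with $y_\xi$ small. We choose small elements $z_\xi$, $\xi<\nu$, by induction. Let $r=eb_c-\bigvee_{\zeta<\xi}z_\zeta$. Then $w((e-\bar r)b_c)\le|\xi|+\aleph_0<\nu$, so $\bar r=e$. By Lemma 2.5 there is a small $z\le r$ with cover $e$. Put $z_\xi=z\vee ry_\xi$. $\square$

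**3.4 Theorem.** *Two towers of density $\le\aleph_n$ are isomorphic iff they have the same profile, and every element of $\mathcal P_0$ occurs. So the number of such towers is $F(F(F(1)))$, where $F(x)=(n+2)^{(n+1)x}-1$.*

**Proof.** The profile is invariant under isomorphisms. For $m\in\mathcal P_0$ we define a labelled tree $S_m$. The root has profile $m$. A node of profile $m'$ has $m'(c)^*$ successors of colour $c$. A node $s$ of colour $(\kappa,m'')$ has profile $m''$ and $K_s=\kappa$.

Suppose $X$ has profile $m$. We build an $S_m$-frame level by level, so that $[u_s]$ has the colour of $s$. Given $u_r$, apply Lemma 3.3 to $[u_r]$ and each colour $c$. By Lemma 2.5, each of the resulting elements is $[u_s]$ for some $u_s\ge0$ with $Nu_s=u_r$. It has colour $c$ by Lemma 3.2. Lemma 2.10 now gives $X\cong X(S_m)$.

Conversely, $X(S_m)$ has density $\le\aleph_n$. By Theorem 2.8 (ii) and downward induction, $1_s$ has the colour of $s$, and $b_c$ is the join of the $1_s$ with $s$ of colour $c$. So $X(S_m)$ has profile $m$. $\square$

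For $n=0$ the number is $1$. Thus $T$ is separably categorical, and hence complete.

**3.5 Corollary.** *If $0<n<\omega$, $\lambda=\aleph_n$ and $X,X'$ are towers of density $\lambda$, then $X\equiv^\lambda_\omega X'$ implies $X\cong X'$.*

**Proof.** View towers as discrete structures with the relations $\|t(\bar x)\|\le r$, $t$ a term. It suffices to express the profile in $L_{\infty\lambda}$. Let $k<n$.

The inequality $\tau([f])\le\aleph_k$ says that there are $\aleph_k$ components of $f$ such that every component of $f$ is a limit of finite Boolean combinations of these and of the components $[u]f$, $u\in X_{i-1}$. The inequality $w([u]b_c)\le\aleph_k$ says that there are $\aleph_k$ elements such that no $f$ of colour $c$ with $[Nf]\le[u]$ is disjoint from all of them. The equation $w([u]b_c)=0$ says that there is no such $f$ at all. By downward induction, all colours and profiles are expressible. $\square$

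## 4. On stability of the theory

Our next task is to show that $T$ satisfies all the hypotheses on the structure side of Theorem 1.1. We use the following forms of these conditions. For $\omega$-stable first-order theories they agree with the usual ones (for depth, assuming no DOP).

- A theory *has no DOP* if the $\aleph_1$-prime model over two $\aleph_1$-saturated models, independent over a common $\aleph_1$-saturated submodel, is $\aleph_1$-minimal over them.
- It *has no OTOP* if there is a prime and atomic model over every independent pair of models.
- It is *shallow* if there is no infinite strictly increasing elementary chain of separable models $M^k$ in which each $\mathrm{tp}(M^{k+2}/M^{k+1})$ is orthogonal to $M^k$.

Call a closed substructure $M$ of a tower $X$ *full* if it is closed under $(u,f)\mapsto[u]f$, for $u\in M_{i-1}$ and $f\in M_i$. A subtower is full. Indeed, $[u]g=\lim_k(g\wedge k|u|)$ for $g\in M_{i-1}^+$, and by the proof of Lemma 2.4 this determines $[u]f$.

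For a thread in a full substructure $M$, let $A_i^M=\{b\in A_i:bu_i\in M_i\}$. These are complete subalgebras, $A^M_{i-1}\subseteq A^M_i$, and Lemma 2.7 gives
$$E(\phi\mid A_{i-1})=E(\phi\mid A^M_{i-1})\qquad(\phi\in L^\infty(A_i^M)).\tag{$*$}$$
In a separable tower, every positive weak unit of norm one lies on a thread $u_0,\dots,u_3$ of weak units, by Lemma 2.5.

**4.1 Definition.** Let $M$ be a separable subtower of $X$. We say that $X$ is *roomy* over $M$ if for $i=1,2,3$:

(a) for every $u\in M_{i-1}^+$ there is $v\in X_i^+$, disjoint from $M_i$, with $Nv=u$;

(b) for every $k\ge1$ there are disjoint $b_1,\dots,b_k\in B_i$ with $N(b_jf)=k^{-1/p_i}Nf$ for all $f\in M_i$ and all $j$.

Roominess is preserved when $X$ is enlarged or $M$ is made smaller. By Lemma 2.5 it is enough to check (a) for one weak unit $u$.

**4.2 Lemma.** *Every separable tower $M$ has a separable roomy extension $M^+$, unique up to isomorphism over $M$.*

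**Proof.** Fix a thread $(u_i)$ of weak units of $M$. By Lemma 2.7 and Theorem 2.8, fix coordinates $\xi_i$ for $A_i^M$ over $A^M_{i-1}$, indexed by $\omega$.

Let $X$ be separable and roomy over $M$. By $(*)$, $\xi_i$ is independent of $A_{i-1}$. Let $C_i$ be the complete algebra generated by $A_{i-1}$ and $A_i^M$. By (b), for every $k$ the unit of $A_i$ splits into $k$ events $b_j$ of measure $1/k$, each independent of $C_i$.

If $a$ were a relative atom over $C_i$, we would have $ab_j=ac_j$ for disjoint $c_j\in C_i$. Then $\mu(a)\le\sum_j\mu(b_jc_j)\le1/k$ for all $k$. So there are no relative atoms, and $A_i$ has coordinates $\eta_i$ over $C_i$, indexed by $\omega$. Together, $\xi_i$ and $\eta_i$ are coordinates for $A_i$ over $A_{i-1}$.

By (a), the cover of $[u_{i-1}]-[u_i]$ is $[u_{i-1}]$. Choose $v_i\in X_i^+$ with
$$[v_i]=[u_{i-1}]-[u_i],\qquad Nv_i=u_{i-1}.$$
Continue the thread of $v_i$ up to level $3$ by vectors with the same band. All these vectors and the $u_i$ form an $S$-frame, for a tree $S$ which does not depend on $X$. Under the isomorphism $X\cong X(S)$ of Lemma 2.10, the image of an element of $M$ depends only on the $u_i$ and $\xi_i$. This proves uniqueness.

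For existence, use the $\xi_i$ to embed $M$ along the corresponding branch of $S$. Then $X(S)$ is roomy over this copy: the nodes $v_i$ give (a) and the coordinates $\eta_i$ give (b). $\square$

**4.3 Theorem.** *$T$ is model complete and $\omega$-stable. A tower is $\aleph_1$-saturated iff it is roomy over all its separable subtowers.*

**Proof.** By the form of the axioms, there is a continuous chain $(M^\alpha)_{\alpha<\omega_1}$ of separable towers, each $M^{\alpha+1}$ roomy over $M^\alpha$. Closed unboundedly many $M^\alpha$ are elementary in the union. So some separable tower has a separable roomy elementary extension. By separable categoricity and Lemma 4.2, $M\prec M^+$ for every separable $M$.

Let $M\subseteq P$ be separable towers. Then $P^+$ is roomy over both, so $M\prec P^+$ and $P\prec P^+$. Hence $M\prec P$, and model completeness follows by the Löwenheim–Skolem theorem. Since $P^+\cong M^+$ over $M$, every type over $M$ is realized in the separable model $M^+$. So $T$ is $\omega$-stable.

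An $\aleph_1$-saturated extension of $M$ contains a copy of $M^+$ over $M$, so it is roomy over $M$. Conversely, roominess has countably many witnesses. So a roomy extension of $M$ contains a copy of $M^+$ and realizes all types over $M$. $\square$

**4.4 Theorem.** *Let $M,M'$ be subtowers of $X$. The definable closure of $M\cup M'$ is a subtower, and it is $\aleph_1$-saturated if $M$ and $M'$ are. In particular, $T$ has neither DOP nor OTOP.*

**Proof.** Let $D$ be the least full substructure containing $M\cup M'$. The operation $[u]f$ commutes with the automorphisms of every extension, so $D$ lies in the definable closure. If $D$ is a tower, it is an elementary submodel and therefore equals the definable closure.

For every $f\in D_i$ there are $v\in M_i$ and $v'\in M'_i$ with $[f]\le[v]\vee[v']$, because the elements with this property form a full substructure.

We check 2.2 (iii). Let $u\in D_{i-1}^+$. There are positive $g\in M_i$ and $g'\in M_i'$ with $[u]\le[N(g+g')]$. Apply the construction of Lemma 2.5 to $f=[u](g+g')$. It stays inside $D$.

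We check 2.2 (iv). By $(*)$ and Theorem 2.8 (i), it suffices to show that for a thread in $D$, the algebra $A_i^D$ has no relative atom $a$ over $A_{i-1}^D$. By shrinking $a$ and by symmetry, we may assume that $a\le[v]$ for some $v\in M_i^+$. In $M$, split $[v]$ into $b_1,\dots,b_k$ with $N(b_jv)=k^{-1/p}Nv$. Then $ab_j=ae_j$ for disjoint $e_j\in B_{i-1}$, and
$$N(av)=\sum_je_jN(ab_jv)\le k^{-1/p}Nv .$$
As $k$ is arbitrary, $a=0$. So $D$ is a tower.

Now let $M,M'$ be $\aleph_1$-saturated and let $P\subseteq D$ be a separable subtower. We work in $D$ and show that it is roomy over $P$.

For 4.1 (a), let $u\in P_{i-1}^+$ and $[u]\le[y]\vee[y']$ with positive $y\in M_{i-1}$, $y'\in M'_{i-1}$. By Theorem 4.3 there are uncountably many disjoint $g\in M_i^+$ with $Ng=y$. One of them is disjoint from $P_i$. Find $g'\in M_i'$ in the same way, and apply Lemma 2.5 to $[g]\vee[g']$.

For 4.1 (b), choose positive unit vectors $v\in M_i$ and $v'\in M_i'$ such that $P_i$ lies in the band $[v]\vee[v']$. Use the thread of $v$. Applying Theorem 4.3 $\omega_1$ times in $M$, we get partitions $(b_j^\alpha)_{1\le j\le k}$ of $[v]$, $\alpha<\omega_1$, such that the functions $r_j^\alpha=1_{b_j^\alpha}-1/k$ satisfy
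$$E(r_j^\alpha r_j^\beta\mid A_{i-1})=0\qquad(\alpha\ne\beta).$$
For fixed $j$, the subspaces $L^\infty(A_{i-1})r_j^\alpha$ of $L^2(A_i)$ are therefore pairwise orthogonal. So for each bounded $\phi$ we have $E(|\phi|^pr_j^\alpha\mid A_{i-1})=0$ for all but countably many $\alpha$.

By separability, one of these partitions, say $(b_j)$, satisfies $N(b_jf)=k^{-1/p}Nf$ for all $f\in[v]P_i$. Similarly, a partition $(b_j')$ of $[v']$ does this for all $f\in([v']-[v])P_i$. By 2.2 (ii), the elements $b_j\vee(b'_j-[v])$ are as required. $\square$

**4.5 Lemma.** *Let $M$ be a separable tower. Each of the following conditions on $x$ determines a complete type over $M$.*

*$\pi_y$, for $0\ne y\in M_{i-1}^+$: $\ x\ge0$, $Nx=y$ and $x$ is disjoint from $M_i$.*

*$\rho_y$, for $0\ne y\in M_i^+$: $\ x=[x]y$ and $N([x]f)=2^{-1/p}N([y]f)$ for all $f\in M_i$.*

**Proof.** Both conditions are realized in $M^+$. Let $x$ satisfy one of them in a separable tower $X$ roomy over $M$. We arrange the isomorphism $X\cong X(S)$ of Lemma 4.2 so that the image of $x$ does not depend on $x$ or $X$. By model completeness this is enough.

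For $\pi_y$, after scaling we may choose the thread so that $y=[y]u_{i-1}$. Let $v=x+x'$, where $x'\ge0$ is disjoint from $M_i$ and $Nx'=u_{i-1}-y$. Then $Nv=u_{i-1}$ and $x=[y]v$. By Lemma 2.5 (ii), remove the band $[u_{i-1}]-([u_i]\vee[v])$ from $X$. The remaining subtower is still roomy over $M$, and in it we can take $v_i=v$.

For $\rho_y$, take $b_1$ from 4.1 (b) with $k=2$, and let $b=[x]\vee b_1([u_i]-[y])$. This event has measure $\frac12$ and is independent of $C_i$. Adjoining it to $C_i$ creates no relative atoms, so we can take it as the first term of $\eta_i$. Finally, $x=by$. $\square$

As $M$ varies, each condition defines a global type which is invariant over $y$. Hence, if $M\subseteq P$ are separable, the condition over $P$ gives the nonforking extension of the type over $M$.

**4.6 Theorem.** *$T$ is shallow.*

**Proof.** Let $M^0\subseteq\dots\subseteq M^5$ be separable towers such that each $\mathrm{tp}(M^{k+2}/M^{k+1})$ is orthogonal to $M^k$. We show that $M^4=M^5$. By orthogonality, if $y\in M^k$, then any realization of $\pi_y$ or $\rho_y$ over $M^{k+1}$ also realizes it over $M^{k+2}$.

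Work in $X=(M^5)^+$. Let $s_i^k\in B_i$ be the band generated by $M_i^k$, and let $y$ be a positive weak unit of $M^k_{i-1}$. By Lemma 2.5 there is $x\ge0$ with $Nx=y$ and $[x]=s_{i-1}^k-s_i^{k+1}$. It realizes $\pi_y$ over $M^{k+1}$, so it is disjoint from $M_i^{k+2}$. Thus
$$s_{i-1}^k\,s_i^{k+2}\le s_i^{k+1}.$$
Since $s_i^{k+2}\le s_{i-1}^{k+2}$, induction on $i$ gives $s_i^k=s_i^i$ for $i\le k\le5$. So a thread $(u_i)$ of weak units of $M^3$ consists of weak units of $M^5$. Write $A_i^k$ for $A_i^{M^k}$.

If $M^4\ne M^5$, let $i$ be least with $A_i^4\ne A_i^5$. Take $a\in A_i^5\setminus A_i^4$ and put $\phi=1_a-E(1_a\mid A_i^4)$. By Theorem 2.8 (i) and the proof of Lemma 4.2, some $b\in A_i$ has conditional probability $(1+\phi)/2$ over the algebra generated by $A_{i-1}$ and $A_i^5$.

By $(*)$ and the choice of $i$, we have $E(\phi\psi\mid A_{i-1})=E(\phi\psi\mid A^4_{i-1})=0$ for all $\psi\in L^\infty(A_i^4)$. So $bu_i$ realizes $\rho_{u_i}$ over $M^4$. It does not realize it over $M^5$, since $\mu(ab)>\mu(a)/2$. This is a contradiction. $\square$

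## 5. On nonstructure from $\aleph_\omega$ on

In this chapter $\lambda\ge\aleph_\omega$. A *triple system* is a structure $\mathcal R=(V,R)$ with $|V|=\lambda$ and $R\subseteq V^3$, in which every element of $V$ occurs in some triple.

**5.1 Definition.** Let $\mathcal R$ be a triple system. Let $S$ be the labelled tree which has:

(i) one node of level $1$, labelled $V\times\omega$;

(ii) a node $j$ of level $2$, labelled $\omega$, for each $j\in R$;

(iii) successors $(j,n)$ of $j$, labelled $\omega_n$, for $n<\omega$.

A point of $2^{V\times\omega}$ is a family of reals $x_v\in2^\omega$, $v\in V$. For $j=(v_1,v_2,v_3)\in R$, define $z_j\in2^\omega$ by
$$z_j(0)=1,\qquad z_j(3m+l)=x_{v_l}(m)\quad(l=1,2,3).$$
Let $e_{j,n}\in B_1$ be the event $z_j(n)=1$, and let
$$b=\bigvee_{j,n}e_{j,n}1_{(j,n)}\in B_3 .$$
Since $e_{j,0}=1$, we have $\bar b=1$. We define $X(\mathcal R)=bX(S)$.

By Lemma 2.5 (ii) this is a tower. Its density is at most $\lambda$, since $S$ and all labels have size $\le\lambda$. It is exactly $\lambda$, since there are $\lambda$ disjoint unit vectors.

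**5.2 Lemma.** *If $X(\mathcal R)\cong X(\mathcal R')$, then the measure algebra of $2^\lambda$ forces $\mathcal R\cong\mathcal R'$.*

**Proof.** We mark the objects belonging to $\mathcal R'$ by primes. The isomorphism induces compatible isomorphisms $\sigma:B_i\to B_i'$.

By Theorem 2.8 (ii), every nonzero element below $b1_{(j,n)}$ has type $\aleph_n$. So the join of all small homogeneous elements of type $\aleph_n$ in $B_3$ is $\bigvee_je_{j,n}1_{(j,n)}$. Its cover in $B_2$ is
$$d_n=\bigvee_je_{j,n}1_j .$$
Hence $\sigma(d_n)=d_n'$ for all $n$.

For $j\in R$ and $k\in R'$, let $y_{jk}=\sigma(1_j)1_k\in B_2'$. For every $n$,
$$y_{jk}\,\sigma(e_{j,n})=y_{jk}\,d_n'=y_{jk}\,e'_{k,n}.$$
Thus $y_{jk}$ is disjoint from the symmetric difference of $\sigma(e_{j,n})$ and $e'_{k,n}$. That difference lies in $B_1'$, so the cover $\bar y_{jk}$ is also disjoint from it. Moreover $\bigvee_k\bar y_{jk}=1$ for each $j$, and $\bigvee_j\bar y_{jk}=1$ for each $k$.

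Let $G$ be generic for $B_1'$. Then $\sigma^{-1}G$ is generic for $B_1$. The two filters give pairwise distinct reals $x'_v$, $v\in V'$, and pairwise distinct reals $x_v$, $v\in V$. If $\bar y_{jk}\in G$, then $z_j=z'_k$. By genericity,
$$\{z_j:j\in R\}=\{z_k':k\in R'\}.$$
So $v\mapsto x_v$ and $v\mapsto x'_v$ map $\mathcal R$ and $\mathcal R'$ isomorphically onto the same triple system of reals. $\square$

**5.3 Lemma.** *If $\mathcal R\equiv_t^\lambda\mathcal R'$, then $X(\mathcal R)\equiv_t^\lambda X(\mathcal R')$.*

**Proof.** For $Y\subseteq V$, let $X^Y$ consist of the elements of $X(\mathcal R)$ which vanish at the nodes $j$ and $(j,n)$ with $j\notin Y^3$, and which do not depend on the coordinates in $(V\setminus Y)\times\omega$. This is a closed substructure. Every element lies in $X^Y$ for some countable $Y$.

A partial isomorphism $Y\to Y'$ between the triple systems induces an isomorphism of the corresponding substructures, by renaming nodes and coordinates. Larger partial isomorphisms induce extensions of it.

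So $\exists$ covers each move of $\forall$ by a set $Y$ of size $<\lambda$. She answers $Y$ by her strategy in $G_t^\lambda(\mathcal R,\mathcal R')$, and then applies the induced map or its inverse. $\square$

Below, $pred(x)$ is the set of predecessors of $x$ in $t$.

**5.4 Lemma.** *Let $\lambda$ be regular. Let $t$ be a tree of size $\le\lambda$ without a chain of length $\lambda$, such that $\lambda^{|pred(x)|}\le\lambda$ for all $x\in t$. Then there are triple systems $\mathcal R^0\equiv_t^\lambda\mathcal R^1$ which are nonisomorphic in every extension by a probability algebra.*

**Proof.** Let $U$ be the tree of all sequences $\eta=((x_\xi,\gamma_\xi))_{\xi<\alpha}$, $\alpha<\lambda$, such that:

(i) $x_\xi\in t$ and $\xi<\gamma_\xi<\lambda$;

(ii) if $\xi<\zeta<\alpha$, then $\eta(\xi)=\eta(\zeta)$ or $x_\xi<x_\zeta$;

(iii) the $x_\xi$ have an upper bound in $t$.

Such a sequence is determined by an upper bound $x$ together with, for each $y\le x$, an interval and a value of $\gamma$. So $|U|\le\lambda$. A branch of length $\lambda$ in $U$ would take each value only on a bounded set, and so would give a chain of length $\lambda$ in $t$. Hence $U$ has no such branch.

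A probability algebra does not add one. If it did, choose for each $\alpha<\lambda$ a condition deciding the node of the branch at level $\alpha$. For some $k$, $\lambda$ of these conditions have measure $>1/k$. By $\lambda\to(\lambda,\omega)^2$, $\lambda$ of those are pairwise compatible. Their nodes give a branch in the ground model.

For $\epsilon<2$ and $\alpha<\lambda$, let $H_\alpha^\epsilon$ be the set of finite subsets of level $\alpha$ of $U$ whose size has parity $\epsilon$. We treat the sets $H^\epsilon_\alpha$ as disjoint from each other and from $\lambda$, and write $+$ for symmetric difference. Consider the following partial functions on $H^\epsilon=\bigcup_\alpha H_\alpha^\epsilon$:

- for each $c\in H^0_\alpha$, the translation $a\mapsto a+c$ of $H_\alpha^\epsilon$;
- for $\alpha<\beta$, the map $a\mapsto\sum_{\eta\in a}\{\eta\restriction\alpha\}$ from $H_\beta^\epsilon$ to $H_\alpha^\epsilon$.

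List them as $F_\xi$, $\xi<\lambda$, in the same order for both values of $\epsilon$. Let $\mathcal R^\epsilon$ have universe $\lambda\cup H^\epsilon$. Its triples are $(\xi,\zeta,\zeta)$ for $\xi\le\zeta<\lambda$, and $(\xi,a,F_\xi(a))$ for $a\in\mathrm{dom}\,F_\xi$.

Suppose that in an extension by a probability algebra there is an isomorphism $\mathcal R^0\to\mathcal R^1$. It fixes $\lambda$ pointwise, so it commutes with all $F_\xi$. Let $a_\alpha\in H^1_\alpha$ be the image of $\emptyset\in H^0_\alpha$. These finite sets are nonempty, and $a_\alpha=\sum_{\eta\in a_\beta}\{\eta\restriction\alpha\}$ for $\alpha<\beta$. Their sizes do not decrease, so they are eventually constant. From that point on, restriction is a bijection $a_\beta\to a_\alpha$. This gives a branch of length $\lambda$ in $U$, a contradiction.

In the game, $\exists$ builds an increasing sequence of nodes of $U$. Suppose $\forall$ plays $x\in t$ and a sequence from $\lambda\cup\bigcup_{\alpha<\gamma}H_\alpha^\epsilon$. We may take $\gamma<\lambda$ larger than the length of the union of her earlier nodes. She extends that union to a node $\eta$ of length $\gamma$, using the constant value $(x,\gamma)$. She then answers by the identity on $\lambda$ and by $a\mapsto a+\{\eta\restriction\alpha\}$ on the levels $\alpha\le\gamma$. This is a partial isomorphism extending the earlier ones. $\square$

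**5.5 Theorem.** *For every $\lambda\ge\aleph_\omega$, $I(\lambda,T)=2^\lambda$. If $\lambda$ and $t$ are as in Lemma 5.4, there are nonisomorphic towers $X\equiv_t^\lambda X'$ of density $\lambda$.*

**Proof.** For $Y\subseteq\lambda$, consider the triple system on $\lambda$ with triples $(\xi,\zeta,\zeta)$ for $\xi<\zeta$, and $(\xi,\xi,\xi)$ for $\xi\in Y$. These systems are pairwise nonisomorphic in every forcing extension. So Lemma 5.2 gives $2^\lambda$ nonisomorphic towers, the largest possible number. The second claim follows from Lemmas 5.2–5.4. $\square$

## 6. On Banach spaces

It remains to show that the Banach space $X_3$ determines the tower $X$, and that these spaces form an elementary class. A *sign change* is an operator $2b-1$ with $b\in B_3$. Let $\nu_3f=|f|$, $\nu_2=N_3$ and $\nu_1=N_2N_3$. By Lemma 2.5, $\nu_i$ maps $X_3$ onto $X_i^+$. In particular, $X$ and $X_3$ have the same density.

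**6.1 Lemma.** *Let $f,g\in X_i$. The number $\|(|f|^q+|g|^q)^{1/q}\|^q$ is at most $\|f\|^q+\|g\|^q$ if $1\le q\le p_1$, and at least $\|f\|^q+\|g\|^q$ if $q\ge p_i$.*

**Proof.** Normalize $|f|+|g|$ and apply Lemma 2.7 to its thread. The conditional Minkowski inequality with exponent $p_i/q$, or its reverse, compares $N((|f|^q+|g|^q)^{1/q})$ with $((Nf)^q+(Ng)^q)^{1/q}$ in the required direction. Now use induction on $i$. $\square$

**6.2 Lemma.** *Let $X,X'$ be towers and $L:X_3\to X_3'$ a surjective linear isometry. After composition with a sign change, $L$ extends to an isomorphism $X\cong X'$.*

**Proof.** We first recover disjointness from the norm. Let $f,g\in X_3$, $h=|f|\wedge|g|$, $q=p_3$ and $m(c)=\max_\pm\|f\pm cg\|$. Lemma 6.1 with exponent $2$ gives $m(c)\ge\|(f^2+c^2g^2)^{1/2}\|$. Also $(f^2+c^2g^2)^{1/2}\ge(|f|^q+c^2h^q)^{1/q}$. So Lemma 6.1 with exponent $q$ gives
$$m(c)^q\ge\|f\|^q+c^2\|h\|^q .$$
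If $h=0$, then $m(c)^{p_1}\le\|f\|^{p_1}+|c|^{p_1}\|g\|^{p_1}$. As $p_1>2$, we conclude that $f$ and $g$ are disjoint iff $m(c)^q=\|f\|^q+o(c^2)$ as $c\to0$.

Hence $L$ maps bands onto bands, and there is an isomorphism $\sigma:B_3\to B_3'$ with $Lb=\sigma(b)L$. Take a maximal disjoint family of positive vectors $f_j$. After a sign change, all $Lf_j$ are positive, and then so are all $L(bf_j)$. By density $L$ is positive, and so it is a lattice isomorphism.

Next we recover $B_1$ and $B_2$. For $b\in B_3\setminus B_0$, let $\delta(b)$ be the infimum of $\|f+g\|$ over unit vectors $f\in bX_3$ and $g\in(1-b)X_3$. We claim that
$$\delta(b)=2^{1/p_i}\quad\text{for } b\in B_i\setminus B_{i-1}.$$
The vectors $\nu_if$ and $\nu_ig$ are disjoint and have sum $\nu_i(f+g)$. So $\delta(b)\ge2^{1/p_i}$ by Lemma 6.1. On the other hand, the covers of $b$ and $1-b$ in $B_{i-1}$ meet. By Lemma 2.5 we can therefore choose $f,g$ with $N_i\nu_if=N_i\nu_ig$, and then 2.2 (ii) gives $\|f+g\|=2^{1/p_i}$. This proves the claim. So $\sigma$ maps each $B_i$ onto $B_i'$.

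Finally, suppose $L$ is defined on $X_i$, as a lattice isometry inducing $\sigma$. We have $Nf\le Ng$ iff $\|ef\|\le\|eg\|$ for all $e\in B_{i-1}$. So $L(Nf)=N(Lf)$ defines an order isomorphism between the positive cones on level $i-1$. It is homogeneous, preserves norms and satisfies $Le=\sigma(e)L$.

Hence it is additive on the multiples $\phi u$ of a fixed $u\ge0$ by positive simple functions. By uniform approximation and monotonicity it is additive on the whole cone. So it extends to a lattice isometry $X_{i-1}\to X'_{i-1}$. $\square$

**6.3 Lemma.** *A Banach space $Z$ is elementarily equivalent to $L_{p_1}(L_{p_2}(L_{p_3}))$ iff it is isometric to $X_3$ for some tower $X$.*

**Proof.** One direction follows from the completeness of $T$. For the other, by taking an ultrapower we may assume that $Z$ is an elementary subspace of $X_3$, for some tower $X$.

Let $\varphi$ be a formula of $T$, with free variables in the sort $X_3$, whose value in every tower is invariant under sign changes. By the Keisler–Shelah theorem and Lemma 6.2, its value at a tuple depends only on the type of the tuple in the language of Banach spaces. By compactness of the type spaces, $\varphi$ is a uniform limit of formulas of that language. Hence, with variables ranging over unit balls and $\bar f$ in $Z$,
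$$\inf_{\bar h\in Z}\varphi(\bar h,\bar f)=\inf_{\bar h\in X_3}\varphi(\bar h,\bar f).\tag{$**$}$$

Let $\beta(f,g)=f^+\wedge|g|-f^-\wedge|g|$ be Lacey's function (see [Ra]). The formula $\|h-\beta(f,g)\|$ is invariant under sign changes. So by $(**)$, $Z$ is closed under $\beta$.

Take a maximal disjoint family $(f_j)$ of nonzero elements of $Z$. After moving $Z$ by a sign change, all $f_j$ are positive. For $g\in Z$, the vectors
$$[f_j]g=\lim_k\beta(g,kf_j),\qquad[f_j]|g|=\lim_k\beta(kf_j,g)$$
lie in $Z$. By maximality $g=\sum_j[f_j]g$. Therefore $|g|\in Z$, and $Z$ is a sublattice.

Let $M$ be the closed substructure of $X$ generated by $Z$. Then $M_3=Z$, and terms in $|f_1|,\dots,|f_k|$, with $f_j$ in the unit ball of $Z$, are dense in $M$. Every element of the unit ball of $X_i$ has the form $\nu_ih-\nu_ih'$, with $h,h'$ in the unit ball of $X_3$.

So, for a dense set of parameters from $M$, each of 2.2 (iii) and (iv) says that a formula invariant under sign changes has infimum $0$ over $h,h'$. By $(**)$ these axioms hold in $M$. Thus $M$ is a tower. $\square$

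By Lemmas 6.2 and 6.3, $X\mapsto X_3$ induces a bijection between the isomorphism types of towers and the isometry types of models of the theory of $L_{p_1}(L_{p_2}(L_{p_3}))$. It preserves density and the relations $\equiv^\lambda_t$. Together with Chapters 3–5, this gives our result.

**6.4 Conclusion.** *Let $2<p_1<p_2<p_3<\infty$. The theory $T$ of towers is complete, separably categorical, $\omega$-stable and shallow, and has neither DOP nor OTOP. Let $T'$ be either $T$ or the theory of the Banach space $L_{p_1}(L_{p_2}(L_{p_3}))$. Then:*

*(i) $I(\aleph_n,T')$ is finite for every $n<\omega$.*

*(ii) $I(\lambda,T')=2^\lambda$ for every $\lambda\ge\aleph_\omega$.*

*(iii) Let $\lambda>\aleph_\omega$ be regular. Assume that $t=\omega$, or that $\lambda^{<\lambda}=\lambda$ and $t$ is any tree of size $\le\lambda$ without a chain of length $\lambda$. Then $T'$ has models $\mathcal A,\mathcal B$ of density $\lambda$ with*
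$$\mathcal A\equiv_t^\lambda\mathcal B\quad\text{and}\quad\mathcal A\not\cong\mathcal B .$$

## References

[BBH] I. Ben Yaacov, A. Berenstein and C. W. Henson, Model-theoretic independence in the Banach lattices $L_p(\mu)$, Israel J. Math. 183, 2011, 285–320.

[BBHU] I. Ben Yaacov, A. Berenstein, C. W. Henson and A. Usvyatsov, Model theory for metric structures, in: Model Theory with Applications to Algebra and Analysis, vol. 2, London Math. Soc. Lecture Note Ser. 350, 2008, 315–427.

[BY] I. Ben Yaacov, Uncountable dense categoricity in cats, J. Symbolic Logic 70, 2005, 829–860.

[Fr] D. H. Fremlin, Measure Theory, vol. 3: Measure Algebras (Torres Fremlin, Colchester, 2002).

[HHL] B. Hart, E. Hrushovski and M. C. Laskowski, The uncountable spectra of countable theories, Ann. of Math. 152, 2000, 207–257.

[HLR] R. Haydon, M. Levy and Y. Raynaud, Randomly Normed Spaces (Hermann, Paris, 1991).

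[HR] C. W. Henson and Y. Raynaud, On the theory of $L_p(L_q)$-Banach lattices, Positivity 11, 2007, 201–230.

[HS] T. Hyttinen and S. Shelah, Constructing strongly equivalent nonisomorphic models for unsuperstable theories, Part B, J. Symbolic Logic 60, 1995, 1260–1272.

[HT] T. Hyttinen and H. Tuuri, Constructing strongly equivalent nonisomorphic models for unstable theories, Ann. Pure Appl. Logic 52, 1991, 203–248.

[LT] J. Lindenstrauss and L. Tzafriri, Classical Banach Spaces II (Springer, Berlin, 1979).

[Ma] D. Maharam, Decompositions of measure algebras and spaces, Trans. Amer. Math. Soc. 69, 1950, 142–160.

[MN] P. Meyer-Nieberg, Banach Lattices (Springer, Berlin, 1991).

[Ra] Y. Raynaud, New axiomatizable classes of Banach spaces via disjointness-preserving isometries, arXiv:1603.07510.

[Sh1] S. Shelah, Classification Theory, Stud. Logic Found. Math. 92 (North-Holland, Amsterdam, 2nd rev. ed., 1990).

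[Sh2] S. Shelah, A long EF-equivalence non isomorphic models, arXiv:math/0404222.

[SU] S. Shelah and A. Usvyatsov, Model theoretic stability and categoricity for complete metric spaces, Israel J. Math. 182, 2011, 157–198.
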